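\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cl}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\tr{\operatorname{tr}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\E{\mathbb E}
\def\one{\mathbbm 1}
\def\tp{\widetilde\psi}
\def\ty{\widetilde y}

\begin{document}

\title{The localisation length of one-dimensional\\ random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1991, Fyodorov and Mirlin computed the localisation length of random band matrices of large band width $W$ by a non-rigorous supersymmetric method. Its order of magnitude $W^2$ was recently confirmed, from above by Drogin and from below, up to a factor $W^\epsilon$, by Yau--Yin and Erd\H os--Riabov. We prove the asymptotic formula itself. For the standard band matrix at an energy $E\in(-2,2)$, the reciprocal of the slowest Lyapunov exponent is $(1+o(1))\frac\beta6(4-E^2)W^2$, where $\beta=1$ for real and $\beta=2$ for complex entries. In particular, breaking time-reversal symmetry doubles the localisation length.

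We also prove that the $k$-th slowest exponent is asymptotically $1+\beta(k-1)$ times the slowest one, as predicted by the Dorokhov--Mello--Pereyra--Kumar theory, and that the flux through a sample of length of order $W^2$ is asymptotically log-normal. The results allow for non-Gaussian entries and non-constant variance profiles.
\end{abstract}

\section{Introduction}

\subsection{Band matrices and their Lyapunov exponents}

Let $W\geq1$ and $\beta\in\{1,2\}$. We study the infinite Hermitian random matrix $H=(H_{ij})_{i,j\in\mathbb Z}$ with entries
\[ H_{ij}=\sqrt{S_{i-j}}\;\xi_{ij}~,\qquad i\leq j~.\]
Fix a constant $C_0$. Call a real random variable $\xi$ admissible if $\E\xi=0$, $\E\xi^2=1$, $\E e^{\xi^2/C_0}\leq2$, and $\xi$ has a density bounded by $C_0$. Our assumptions are:
\begin{enumerate}
\item[(A)] $S_j=S_{-j}$ and $\sum_jS_j=1$; further, $C_0^{-1}\leq WS_j\leq C_0$ for $|j|\leq W$, and $S_j=0$ for $|j|>W$;
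\item[(B)] the $\xi_{ij}$, $i\leq j$, are independent, and the law of $\xi_{ij}$ depends only on $j-i$. If $\beta=1$ or $i=j$, then $\xi_{ij}$ is admissible. Otherwise $\xi_{ij}=(\xi'+\mathrm i\xi'')/\sqrt2$ with independent admissible $\xi',\xi''$.
\end{enumerate}
Put $\sigma^2=\sum_jj^2S_j$; this is of order $W^2$. The standard band matrix has $S_j=1/(2W+1)$ in the band, and $\sigma^2=W(W+1)/3$.

Group the sites into blocks $((x-1)W,xW]$, $x\in\mathbb Z$. Then $H$ becomes a quasi-one-dimensional operator with random hopping,
\[ (H\psi)(x)=L_x\psi(x+1)+V_x\psi(x)+L_{x-1}^*\psi(x-1)~,\]
of the kind considered, for $\beta=1$, by Macera and Sodin \cite{MS}. The $W\times W$ matrices $L_x$ are triangular, with the entries $H_{i,i+W}$ on the diagonal. If $H\psi=E\psi$ with $E\in\mathbb R$, then
\[ \binom{L_x\psi(x+1)}{\psi(x)}=T_x\binom{L_{x-1}\psi(x)}{\psi(x-1)}~,\qquad
T_x=\begin{pmatrix}(E-V_x)L_{x-1}^{-1}&-L_{x-1}^*\\ L_{x-1}^{-1}&0\end{pmatrix}.\]
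The transfer matrices $T_x$ are independent and identically distributed. They are symplectic for $\beta=1$ and Hermitian symplectic for $\beta=2$. We normalise the Lyapunov exponents per site, rather than per block:
\[ \gamma_j(E)=\lim_{N\to\infty}\frac1{NW}\,\E\log\mathsf s_j(T_N\cdots T_1)~,\qquad1\leq j\leq2W~,\]
where $\mathsf s_1\geq\mathsf s_2\geq\cdots$ are the singular values. Thus $\gamma_1\geq\cdots\geq\gamma_W\geq0$, and the other exponents are the negatives of these. The localisation length is $1/\gamma_W(E)$.

\subsection{The main results}

For $|E|<2$, set
\begin{equation}\label{eq:ell}
\ell=\ell(E)=\frac\beta2\,(4-E^2)\,\sigma^2~.
\end{equation}

\begin{thm}\label{thm:1}
Assume (A)--(B). For any $\kappa>0$ and $k\geq1$ there exists $C=C(C_0,\kappa,k)$ such that, for $W\geq C$ and $|E|\leq2-\kappa$,
\begin{equation}\label{eq:thm1}
\Big|\,\ell(E)\,\gamma_{W+1-k}(E)-\big(1+\beta(k-1)\big)\Big|\leq CW^{-1/13}~.
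\end{equation}
In particular, the localisation length is $(1+O(W^{-1/13}))\,\ell(E)$.
\end{thm}

\begin{rmk}
To leading order, the answer depends on the law of the entries only through $\beta$ and $\sigma$. The slowest exponents are in the ratio $1:2:3:\cdots$ for $\beta=1$ and $1:3:5:\cdots$ for $\beta=2$.
\end{rmk}

The main theorems of \cite{MS} bound the eigenfunctions and the eigenfunction correlator in terms of $\gamma_W$, which is not evaluated there. Theorem~\ref{thm:1} makes these bounds explicit. For example:

\begin{cor}\label{cor}
In the setting of Theorem~\ref{thm:1}, let $\beta=1$. Almost surely, $H$ has pure point spectrum, and every eigenfunction $\psi$ with eigenvalue $|E|\leq2-\kappa$ satisfies
\[ \limsup_{|i|\to\infty}\frac1{|i|}\log|\psi_i|\leq-\frac{1-CW^{-1/13}}{\ell(E)}~.\]
\end{cor}

The scale $W^2$ was observed numerically by Casati, Molinari and Izrailev \cite{CMI}. Fyodorov and Mirlin \cite{FM1,FM2} predicted the asymptotics of the localisation length by reducing band matrices to the sigma model used by Efetov and Larkin \cite{EL} for thick wires. The dependence on $\beta$ and the equal spacing of the slow exponents are also predicted by the theory of Dorokhov \cite{Do} and Mello--Pereyra--Kumar \cite{MPK}, which postulates an isotropic law for the transfer matrices; see the review \cite{Be}. Rigorous derivations of this theory from a Hamiltonian, such as \cite{BDR,SSB}, concern the limit of weak disorder at fixed width.

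The first polynomial upper bound on the localisation length of band matrices, $W^8$, is due to Schenker \cite{Sch}. For Gaussian models it was improved to $W^7$ by Peled, Schenker, Shamis and Sodin \cite{PSSS}, and to $W^{4+o(1)}$ by Chen--Smart \cite{CS} and Cipolloni--Peled--Schenker--Shapiro \cite{CPSS}; see also Goldstein \cite{Go}. Drogin \cite{Dr1} proved the bound $CW^2$ for a general class of band matrices. In the opposite direction, the Shcherbinas \cite{SS} proved universality of the two-point function on the delocalised side for a Gaussian block model. Delocalisation of the eigenvectors of matrices of size up to $W^{2-\epsilon}$ was proved by Yau and Yin \cite{YY}, and in greater generality by Erd\H os and Riabov \cite{ER}. For the related block Anderson model, Drogin \cite{Dr2} has bounded all the gaps between Lyapunov exponents from below, and Yin \cite{Yi} has determined the localisation length up to factors $W^{\pm\epsilon}$. To our knowledge, the asymptotics \eqref{eq:thm1} is new even for Gaussian entries and $k=1$, as is the bound $\gamma_W\leq CW^{-2}$. Our proof does not rely on these works.

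The second result describes the passage from diffusion to localisation. Let $m(z)$ be the Stieltjes transform of the semicircle law, so that $-1/m=z+m$ and $\Im m>0$. At $z=E$ we have $|m|=1$ and $\Im m=\frac12\sqrt{4-E^2}$. Restrict $H$ to $[1,n]$, where $n\geq W$, and make the right end absorbing:
\begin{equation}\label{eq:G}
G_n=\big(H_{[1,n]}-E-mD_n\big)^{-1}~,\qquad D_n=\operatorname{diag}\Big(\sum_{j>n}S_{i-j}\Big)_{1\leq i\leq n}~,\qquad m=m(E)~.
\end{equation}
The inverse exists almost surely. Indeed, taking imaginary parts shows that a null vector vanishes at the last $W$ sites; it then vanishes everywhere, since $H_{i,i-W}\neq0$. With $\Im A=(A-A^*)/2\mathrm i$, we have the Ward identity
\begin{equation}\label{eq:ward}
\Im G_n=(\Im m)\,G_n^*D_nG_n=(\Im m)\,G_nD_nG_n^*~.
\end{equation}
Hence the local density of states $\mathcal J_n=\Im(G_n)_{11}$ is also the flux which reaches the open end from a source at the site $1$. Denote
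\[ \lambda=\lceil\log^2W\rceil~,\qquad K=\lambda^3~,\qquad n_0=5KW~.\]

\begin{thm}\label{thm:2}
Assume (A)--(B), and fix $E\in(-2,2)$. As $W\to\infty$, the process
\[ \frac12\log\frac{\mathcal J_{n_0+\lfloor t\ell\rfloor}}{\mathcal J_{n_0}}~,\qquad t\geq0~,\]
converges in law, in the Skorokhod space, to $B_t-t$, where $B$ is a standard Brownian motion.
\end{thm}

This is the log-normal law predicted for open quasi-one-dimensional samples; see \cite{Mi}.

\subsection{Main ingredients of the proof}\label{s:ingr}

The term $mD_n$ in \eqref{eq:G} is the average self-energy contributed by the deleted sites. This choice makes $G_n$ nearly a martingale in $n$. The flux is therefore nearly a positive martingale, and the drift of its logarithm is minus one half of the relative variance of its increments. These increments involve only the last $W$ sites, where absorption is strong. Consequently, however long the sample is, estimates are needed only within distance $W\log^CW$ of its open end.

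From now on $|E|\leq2-\kappa$, and $W$ is large. Constants $C,c>0$ may depend on $C_0,\kappa,k$, and on the order of the moment being estimated, but not on $W,n,E$. We write $A\preceq B$ or $A=O_*(B)$ if $|A|\leq\lambda^CB$. A probability is negligible if it is $O(W^{-q})$ for every $q$; the complementary event then has overwhelming probability. Given $n\geq n_0$, we abbreviate
\[ G=G_n~,\qquad D=D_n~,\qquad s=\operatorname{diag}(S_{n+1-i})_{1\leq i\leq n}~,\qquad R_r=(n-rW,n]\cap\mathbb Z~.\]
Diagonal matrices are identified with vectors; $D$ and $s$ are supported in $R_1$. The restriction of a matrix $A$ to $R\times R$ is denoted by $A_R$.

The first ingredient is a local semicircle law on the real axis.

\begin{prop}\label{prop:local}
Assume (A)--(B), and let $n\geq n_0$. On an event $\Omega$ of overwhelming probability, determined by $H_{[1,n]}$,
\begin{equation}\label{eq:local}
\|G_{R_{3K}}\|\preceq1~,\qquad\max_{i,j\in R_{3K}}|G_{ij}-m\delta_{ij}|\preceq W^{-1/2}~.
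\end{equation}
Moreover,
\begin{equation}\label{eq:aver}
\E\,\one_\Omega\Big|\sum_is_i(G_{ii}-m)\Big|\preceq W^{-1}~.
\end{equation}
\end{prop}

The second ingredient describes a wave arriving from a remote source. Such a wave may be exponentially small in $n$, so we normalise it by its flux. Set
\begin{equation}\label{eq:p}
p=\frac{\sqrt2}{\sigma\Im m}~,\qquad\text{so that}\qquad p^2=\frac{4\beta}\ell~.
\end{equation}

\begin{prop}\label{prop:wave}
Assume (A)--(B), and let $n\geq n_0$. Let $\mathcal X$ be a deterministic $k$-dimensional complex space of vectors supported in $[1,W]$, and let $w$ be a deterministic complex vector supported in $R_1$, with $|w_i|\leq C$. With overwhelming probability, the following holds for all $x,x'\in\mathcal X$ such that $\Im\langle x,Gx\rangle=\Im\langle x',Gx'\rangle=1$. The vector $\psi=Gx$ satisfies
\begin{equation}\label{eq:w1}
\max_{i\in R_1}|\psi_i|\preceq W^{-1/2}~,\qquad\sum_iw_i\psi_i\preceq W^{1/3}~,\qquad\sum_is_i|\psi_i|^2=p+O_*(W^{-7/6})~,
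\end{equation}
and so does $\tp=G^\intercal\overline{x'}$. Further,
\begin{equation}\label{eq:w2}
\tp^\intercal w\,\psi\preceq W^{-1/6}~,\qquad\tp^\intercal w\,G\,w\,\psi\preceq W^{-1/12}~.
\end{equation}
\end{prop}

The theorems are deduced from these propositions in Section~\ref{s:main}, and the propositions are proved in Section~\ref{s:res}.

Several of our tools have predecessors. Trading self-energy for randomness so as to keep the resolvent a martingale is the method of characteristics \cite{vSW}, which also underlies \cite{YY,ER}. There the randomness is switched on everywhere at once, whereas we switch it on from left to right, growing the sample as in \cite{Do,MPK}. Resolvents of band matrices with a non-constant imaginary part appear in \cite{BYYY}. The diffusion equation for $|\psi_i|^2$ goes back to \cite{EKYY1}, and our use of Schur complements, stability and fluctuation averaging follows the pattern of \cite{EKYY2}.

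\section{Proof of the main theorems}\label{s:main}

\subsection{The flux matrix; the main technical proposition}

Let $Y_n$ be the restriction of $\Im G_n$ to $[1,W]$. Fix a deterministic $W\times k$ matrix $X$ with $X^*X=\one$, real if $\beta=1$, and put
\[ d_n=\log\det(X^*Y_{n+1}X)-\log\det(X^*Y_nX)~.\]
We shall see that $Y_n>0$. Write $\E_n$ for the expectation conditional on $H_{[1,n]}$.

\begin{prop}\label{prop:main}
Assume (A)--(B). Uniformly in $X$ and $n\geq n_0$,
\begin{equation}\label{eq:main}
\E\,\Big|\E_nd_n+\frac{k(2+\beta(k-1))}\ell\Big|\preceq W^{-25/12}~,\qquad\E\,d_n^4\preceq W^{-4}~.
\end{equation}
If $k=1$, then also $\E\,|\E_nd_n^2-4/\ell|\preceq W^{-25/12}$.
\end{prop}

We relate $Y_n$ to the transfer matrices in Section~\ref{s:tm}, prove the proposition in Section~\ref{s:row}, and derive the theorems in Sections~\ref{s:pf1} and~\ref{s:pf2}.

\subsection{Reduction of the Lyapunov exponents to the flux}\label{s:tm}

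For $u\in\mathbb C^W$, let $\varphi$ be the solution of $(H\varphi)_i=E\varphi_i$, $i\geq1$, which vanishes for $i\leq0$ and equals $u$ on $[1,W]$. For $n\geq W$, define the $2W\times W$ matrix $P_n$ by
\[ P_nu=\binom ab~,\qquad a_i=\sum_{j>n}H_{ij}\varphi_j~,\quad b_i=\varphi_i\qquad(n-W<i\leq n)~.\]
In particular, $P_{NW}=T_N\cdots T_2\binom{E-V_1}{\one}$.

\begin{cl}\label{cl:flux}
Almost surely $Y_n>0$, and
\begin{equation}\label{eq:YP}
(CW)^{-1}P_n^*P_n\leq Y_n^{-1}\leq CW\,P_n^*P_n~.
\end{equation}
Further, $\E|d_n|^q\preceq1$ for every fixed $q$ and all $n\geq W$.
\end{cl}

\begin{proof}
The matrix $G_n^{-1}$ sends $\varphi|_{[1,n]}$ to $-(a+mDb)$. Thus $u=-\Gamma(a+mDb)$, where $\Gamma$ is the upper right $W\times W$ corner of $G_n$. In particular, $\Gamma$ is invertible. By \eqref{eq:ward}, $Y_n=(\Im m)\Gamma D\Gamma^*$, where $D$ is restricted to the last $W$ sites. The number $\langle b,a\rangle=-\langle\varphi,(H_{[1,n]}-E)\varphi\rangle$ is real, whence
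\[ (\Im m)\langle u,Y_n^{-1}u\rangle=\|D^{-1/2}(a+mDb)\|^2=\|D^{-1/2}a\|^2+\|D^{1/2}b\|^2-E\langle b,a\rangle~.\]
Since $|E|\leq2-\kappa$ and $c/W\leq D_i\leq1$ on these sites, \eqref{eq:YP} follows.

Let $i_0=n+1-W$. The data $(a',b')$ at $n+1$ are obtained from $(a,b)$ by
\[ \varphi_{n+1}=\frac{a_{i_0}}{H_{i_0,n+1}}~,\quad a_i'=a_i-H_{i,n+1}\varphi_{n+1}\ \ (i\leq n)~,\quad a_{n+1}'=E\varphi_{n+1}-\sum_{j=i_0}^{n+1}H_{n+1,j}\varphi_j~.\]
The last equation can be solved for $b_{i_0}$. Hence this linear map and its inverse have norm at most $(W\rho)^C$, where $\rho=1+\max_{i\leq n+1}|H_{i,n+1}|+|H_{i_0,n+1}|^{-1}$. By \eqref{eq:YP}, $|d_n|\leq C\log(W\rho)$, and the moments of the right-hand side are $\preceq1$ by (B).
\end{proof}

\begin{cl}\label{cl:lyap}
Let $X$ be independent of $H$ and Haar distributed on the $W\times k$ isometries (real if $\beta=1$). Then, along $n=NW$,
\[ \lim_{n\to\infty}\frac1n\,\E\log\det(X^*Y_nX)=-2(\gamma_W+\cdots+\gamma_{W+1-k})~.\]
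\end{cl}

\begin{proof}
Here $W$ is fixed, and constants may depend on it. We first check that
\begin{equation}\label{eq:dir}
n^{-1}\,\E\log\mathsf s_j(P_n)\longrightarrow\gamma_j~,\qquad1\leq j\leq W~.
\end{equation}
Let $\Phi=T_N\cdots T_2$; it is independent of $V_1$. As $\mathsf s_j(P_n)\leq(3+\|V_1\|)\,\mathsf s_j(\Phi)$, it suffices to bound the product of all $W$ singular values from below.

This product is $\|\Phi^{\wedge W}\mathsf p(V_1)\|$, where $\mathsf p(V)$ is the exterior product of the columns of $\binom{E-V}\one$. Its square is a polynomial of bounded degree in the entries of $V_1$. For admissible $\xi$ and $\alpha\in\mathbb C$ we have $\E\log|\xi-\alpha|\geq\log(1+|\alpha|)-C$. Integrating over one variable at a time, we get
\[ \E\big[\log\|\Phi^{\wedge W}\mathsf p(V_1)\|\;\big|\;\Phi\big]\geq\log\sup_{\|V\|\leq1}\|\Phi^{\wedge W}\mathsf p(V)\|-C~.\]
Graphs of Hermitian matrices (real for $\beta=1$) are dense among the Lagrangian subspaces. Hence the span of the $\mathsf p(V)$, $\|V\|\leq1$, contains the $W$-vector of every Lagrangian subspace. As $\Phi$ is (Hermitian) symplectic, its top $W$ right singular vectors can be chosen to span such a subspace. The supremum is therefore at least $c\|\Phi^{\wedge W}\|$, which proves \eqref{eq:dir}.

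Now let $\mu_1\geq\cdots\geq\mu_k$ be the top eigenvalues of $Y_n$, and $U$ the matrix of their eigenvectors. Then
\[ |\det(X^*U)|^2\,\mu_1\cdots\mu_k\leq\det(X^*Y_nX)\leq\mu_1\cdots\mu_k~,\]
and $\E\log|\det(X^*U)|$ is a finite constant. The claim follows from \eqref{eq:YP} and \eqref{eq:dir}.
\end{proof}

\subsection{Adding one row: proof of Proposition~\ref{prop:main}}\label{s:row}

Let $\mathcal X$ be the complex span of the columns of $X$. Let $\Omega_n$ be the event on which Propositions~\ref{prop:local} and~\ref{prop:wave} apply, the latter for the finitely many weights $w$ used below. It is determined by $H_{[1,n]}$, and until the last paragraph we work on it.

Choose a basis $x_1,\dots,x_k$ of $\mathcal X$, real if $\beta=1$, which is orthonormal for the form $\Im G$. Put $\Delta_{\alpha\alpha'}=\langle x_\alpha,(G_{n+1}-G_n)x_{\alpha'}\rangle$, so that
\begin{equation}\label{eq:dn}
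d_n=\log\det(\one+\Im\Delta)~.
\end{equation}

\paragraph{The increment.}
Deleting the last row and column of $G_{n+1}^{-1}$ leaves the matrix $G^{-1}+ms$. Let $G'$ be its inverse, let $h=(H_{i,n+1})_{i\leq n}$, and set
\[ \psi_\alpha=G'x_\alpha~,\qquad\tp_\alpha=G'^\intercal\overline{x_\alpha}~,\qquad y_\alpha=h^*\psi_\alpha~,\qquad\ty_\alpha=\tp_\alpha^\intercal h~.\]
Recall that $s$ is supported in $R_1$ and $\|s\|\leq C/W$. By the Neumann series, the restrictions of $G'$, $\psi_\alpha$, $\tp_\alpha$ to $R_1$ differ from their counterparts for $G$ by $O_*(W^{-1})$ in norm. Thus the estimates \eqref{eq:local} on $R_1$, \eqref{eq:aver}, \eqref{eq:w1} and \eqref{eq:w2} hold for them as well.

By Schur's formula, the restriction of $G_{n+1}$ to $[1,n]$ is $G'+gG'hh^*G'$. Using $-1/m=E+m$, we have $1/g=1/m-\theta$, where $\theta=\theta_0+\theta_1$ and
\[ \theta_0=h^*G'h-\tr(sG')-H_{n+1,n+1}~,\qquad\theta_1=\sum_is_i(G'_{ii}-m)-mS_0~.\]
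Here $\E_n\theta_0=0$, and $\theta_1$ is determined by $H_{[1,n]}$. Since $G=G'+mG'sG'+m^2G'sGsG'$,
\begin{equation}\label{eq:Delta}
\Delta_{\alpha\alpha'}=g\,\ty_\alpha y_{\alpha'}-m\,\tp_\alpha^\intercal s\psi_{\alpha'}-m^2\,\tp_\alpha^\intercal sGs\psi_{\alpha'}~.
\end{equation}
As $\Im G'\geq0$, we have $-\Im(1/g)\geq\frac12(1-S_0)\Im m$. Therefore
\begin{equation}\label{eq:g}
|g|\leq C~,\qquad g=m+m^2\theta+m^3\theta^2+m^3g\,\theta^3~.
\end{equation}
In every conditional $L^q$ norm, $\theta_0$ and $\theta_1$ are $\preceq W^{-1/2}$, and so are $y_\alpha$ and $\ty_\alpha$. In the same norms, \eqref{eq:w2} and \eqref{eq:Delta} give
\begin{equation}\label{eq:Delta2}
\Delta=m\,\ty\,y^\intercal+O_*(W^{-7/6})~,\qquad\|\Delta\|\preceq W^{-1}~.
\end{equation}

\paragraph{The mean.}
We show that
\begin{equation}\label{eq:drift}
\|\E_n\Delta\|\preceq W^{-25/12}+W^{-7/6}|\theta_1|~.
\end{equation}
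Drop the indices $\alpha,\alpha'$. We have $\E_n\ty y=\tp^\intercal s\psi\preceq W^{-7/6}$, so the leading term in \eqref{eq:g} cancels the second term of \eqref{eq:Delta}. The third term of \eqref{eq:Delta} is $\preceq W^{-25/12}$ by \eqref{eq:w2}. The last term in \eqref{eq:g} contributes $O_*(W^{-5/2})$. It remains to bound $\E_n\theta\,\ty y$ and $\E_n\theta^2\,\ty y$.

Let $\varkappa_i=O(W^{-2})$ be the joint cumulant of $h_i,h_i,\overline h_i,\overline h_i$. By \eqref{eq:local} and \eqref{eq:w2},
\[ \E_n\theta_0\,\ty y=\frac2\beta\,\tp^\intercal sG's\psi+\sum_i\varkappa_iG'_{ii}\tp_i\psi_i\preceq W^{-25/12}~.\]
This bounds $\E_n\theta\,\ty y$ by the right-hand side of \eqref{eq:drift}. Since $\theta_1\preceq W^{-1/2}$, it also bounds the terms of $\E_n\theta^2\,\ty y$ which contain $\theta_1$. The remaining term is
\[ \E_n\theta_0^2\,\ty y=\E_n\theta_0^2\;\E_n\ty y+2\,\E_n\theta_0\ty\;\E_n\theta_0y+\mathcal K~,\]
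where $\mathcal K$ is the joint cumulant of $\theta_0,\theta_0,\ty,y$. The first summand is $\preceq W^{-13/6}$. By \eqref{eq:local} and \eqref{eq:w1},
\[ \E_n\theta_0y=\sum_i\E\big[|h_i|^2\overline h_i\big]\,G'_{ii}\psi_i\preceq W^{-3/2}W^{1/3}~,\]
and similarly for $\ty$. So the second summand is $\preceq W^{-7/3}$.

The cumulant $\mathcal K$ is a sum over partitions of the six factors $h$ into blocks of size at least two which connect the four variables. Each block carries one summation index in $R_1$, and each partition has a weight $O(W^{-3})$. A connected partition into three pairs yields $\tp^\intercal sG'sG's\psi\preceq W^{-3}$, or zero. A connected partition into two blocks, with indices $i,j$, contains a factor $G'_{ij}$ or $G'_{ji}$. It thus contributes
\[ O_*\Big(W^{-3}\cdot W^{-1}\sum_{i,j\in R_1}|G'_{ij}|\Big)=O_*(W^{-5/2})~.\]
The partition into one block contributes $O_*(W^{-3})$. This proves \eqref{eq:drift}.

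\paragraph{The variance.}
By \eqref{eq:w1}, polarisation and \eqref{eq:w2}, up to errors $O_*(W^{-7/6})$,
\[ \E_nyy^*=\E_n\ty\,\ty^*=p\one~,\qquad\E_n\ty\,y^\intercal=0~.\]
If $\beta=1$, then $\ty=y$. If $\beta=2$, then $\E_nyy^\intercal$, $\E_n\ty\,\ty^\intercal$ and $\E_n\ty\,y^*$ vanish. The fourth cumulants of these linear forms are $\preceq W^{-3}$, by the first bound in \eqref{eq:w1}. Wick's formula gives
\[ \E_n\|\ty\|^2\|y\|^2=p^2k\Big(k-1+\frac2\beta\Big)+O_*(W^{-13/6})~,\qquad\E_n(y^\intercal\ty)^2\preceq W^{-13/6}~.\]
Since $\tr(\Im\Delta)^2=\frac12\tr\Delta\Delta^*-\frac12\Re\tr\Delta^2$, we obtain from \eqref{eq:Delta2} and \eqref{eq:p}
\begin{equation}\label{eq:var}
\E_n\tr(\Im\Delta)^2=\frac{2k(2+\beta(k-1))}\ell+O_*(W^{-13/6})~.
\end{equation}

\paragraph{Conclusion.}
On $\Omega_n\cap\{\|\Delta\|\leq\frac12\}$, formula \eqref{eq:dn} reads
\[ d_n=\tr\Im\Delta-\tfrac12\tr(\Im\Delta)^2+O(\|\Delta\|^3)~.\]
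The complementary event has negligible probability by \eqref{eq:Delta2}. Its contribution to all the expectations is negligible too, by the Cauchy--Schwarz inequality, Claim~\ref{cl:flux} and \eqref{eq:Delta2}. By \eqref{eq:aver}, $\E\one_{\Omega_n}|\theta_1|\preceq W^{-1}$. The three assertions now follow from \eqref{eq:Delta2}, \eqref{eq:drift} and \eqref{eq:var}.\qed

\subsection{Lyapunov exponents: proof of Theorem~\ref{thm:1}}\label{s:pf1}

Sum the first estimate in \eqref{eq:main} over $n$, average over $X$, and apply Claim~\ref{cl:lyap}. This gives
\[ \gamma_W+\cdots+\gamma_{W+1-k}=\frac{k(2+\beta(k-1))}{2\ell}+O_*(W^{-25/12})~.\]
Subtracting the same relation for $k-1$, and recalling that $\ell$ is of order $W^2$, we get \eqref{eq:thm1}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\mathcal L$ and $\mathcal V$ be the supports of $L_0$ and $V_0$. By \cite[Theorem~1]{MS}, the spectrum is almost surely pure point and every eigenfunction decays at rate at least $W\gamma_W(E)$ per block, provided that:
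\begin{enumerate}
\item $\|V_0\|$ and $\|L_0^{\pm1}\|$ have a finite moment of some positive order;
\item the Zariski closure of the group generated by $\mathcal L\mathcal L^{-1}$ meets $\mathcal L$;
\item $\mathcal V$ has no non-trivial invariant subspace, and $\mathcal V-\mathcal V$ contains a rank-one matrix.
\end{enumerate}
The first condition holds since $\|L_0^{-1}\|\leq\|L_0\|^{W-1}/\prod_i|H_{i,i+W}|$. The sets $\mathcal L$ and $\mathcal V$ have positive Lebesgue measure among the triangular and the symmetric matrices, respectively. This gives the second condition and the first half of the third. Changing one diagonal entry of $V_0$ gives a rank-one difference. Now apply Theorem~\ref{thm:1}.
\end{proof}

\subsection{Fluctuations of the flux: proof of Theorem~\ref{thm:2}}\label{s:pf2}

Take $k=1$, and let $X$ be the first coordinate vector, so that $d_n=\log(\mathcal J_{n+1}/\mathcal J_n)$. Consider sums over $n_0\leq n<n_0+\lfloor t\ell\rfloor$. By Proposition~\ref{prop:main}, in probability and locally uniformly in $t$,
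\[ \sum\big|\E_nd_n+2/\ell\big|\to0~,\qquad\sum\E_nd_n^2\to4t~,\qquad\sum\E_nd_n^4\to0~.\]
The first relation also gives $\sum(\E_nd_n)^2\to0$. By the martingale functional central limit theorem \cite[Chapter~7]{EK}, $\sum(d_n-\E_nd_n)$ converges in law to $2B_t$. Hence $\sum d_n$ converges to $2B_t-2t$.\qed

\section{Properties of the resolvent near the open end}\label{s:res}

\subsection{Preliminaries}

In this section $n\geq n_0$ is fixed, vectors are indexed by $[1,n]$, and $(Sv)_i=\sum_{j=1}^nS_{i-j}v_j$. The $\ell_2$ norm of $v$ on a set $U$ is $\|v\|_U$, and $\|v\|_r=\|v\|_{R_r}$. We begin with two deterministic facts about $S$.

\begin{cl}\label{cl:stab}
There exists $c_1\in(0,1)$, depending only on $C_0$ and $\kappa$, with the following property. Let $m=m(E+\mathrm i\eta)$, $\eta\geq0$, let $2\lambda<r\leq4K$, and let $v$ take values in a normed space. If
\[ |v_i-m^2(Sv)_i|\leq c_1\max_{|j-i|\leq W}|v_j|+\epsilon\qquad(i\in R_{r-1})~,\]
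then $\max_{R_{r-2\lambda}}|v|\leq C\epsilon+W^{-10}\max_{R_r}|v|$.
\end{cl}

\begin{proof}
We have $|m|\leq1$ and $|1-m^2|\geq c$, hence $|1+m^2|\leq2-c'$. For $i-W\leq j\leq i$, both $S_{i-j}$ and $(S^2)_{ij}$ are at least $c/W$. Let $A=\frac12(\one+m^2S)$. It follows that the rows of $A^2=\frac14(\one+2m^2S+m^4S^2)$ indexed by $R_{4K}$ have $\ell_1$ norm at most $1-2c_1$, for some $c_1>0$.

With $e=v-m^2Sv$, we have $v=A^2v+\frac12(\one+A)e$. Thus $\max_{R_{\rho-2}}|v|\leq(1-c_1)\max_{R_\rho}|v|+\epsilon$ for $\rho\leq r$. Iterate this $\lambda$ times.
\end{proof}

\begin{cl}\label{cl:walk}
For $i\leq n$, let $\pi_i$ be the probability that the random walk on $\mathbb Z$ with step law $(S_j)$, started at $i$, first enters $(n,\infty)$ at the site $n+1$. Then
\[ |\pi_i-\pi_\infty|\leq\frac CW\,e^{-c(n-i)/W}~,\qquad\text{where}\quad\pi_\infty=\frac{\sqrt2}\sigma+O(W^{-2})~.\]
\end{cl}

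\begin{proof}
From any site of $R_1$, the walk passes $n$ within two steps with probability at least $c$. So the expected number of visits to $R_1$ before this passage is at most $C$, and $\pi_i\leq C/W$.

Let $(q_j)_{j=1}^W$ be the law of the strict ascending ladder height; note that $q_j\geq S_j\geq c/W$. The numbers $u_t=\pi_{n+1-t}$ form its renewal sequence. In particular, $u_t=\sum_jq_ju_{t-j}$ for $t>W$, and $u_t\to\pi_\infty=1/\sum_jjq_j$.

The oscillation of $u$ over $W$ consecutive integers contracts by a fixed factor every $W$ steps. Indeed, all subsequent values stay in the current range. At least half of the last $W/2$ values lie in the same half of this range. As $q_j\geq c/W$, this keeps the next $W/2$ values, and then the following $W/2$, away from the opposite endpoint by a fixed fraction of the range. This proves the exponential bound.

For a symmetric walk, the Wiener--Hopf factorisation \cite[Chapters XII and XVIII]{Fe} reads
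\[ 1-\sum_jS_je^{\mathrm ij\tau}=(1-q_0)\Big|1-\sum_{j\geq1}q_je^{\mathrm ij\tau}\Big|^2~.\]
Here $q_0\leq C/W$ is the probability that the weak ladder height is zero. Expanding at $\tau=0$ gives Spitzer's identity $\sigma^2/2=(1-q_0)\pi_\infty^{-2}$.
\end{proof}

We shall need resolvents slightly more general than \eqref{eq:G}. Let $G=(H_{[1,n]}-\mathsf d)^{-1}$, where $\mathsf d$ is any deterministic complex diagonal matrix. Let $G^{(J)}$ be the inverse of the matrix obtained by deleting the rows and columns in $J$, extended by zero. These inverses exist almost surely, since the diagonal entries of $H$ have densities. We use the Schur complement identities
\begin{align}
G_J^{-1}&=H_J-\mathsf d_J-(HG^{(J)}H)_J~,\qquad G=G^{(J)}+G_{\cdot J}\,G_J^{-1}\,G_{J\cdot}~,\label{eq:schur1}\\
Gx&=G^{(J)}x-G_{\cdot J}\,y~,\qquad y=(HG^{(J)}x)|_J\qquad\text{if }x|_J=0~,\label{eq:schur2}
\end{align}
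where $G_J^{-1}$ is the inverse of $G_J$, and a dot stands for all indices.

Conditionally on $G^{(J)}$, the entries $H_{ij}$ with $i\in J$, $j\notin J$ are independent, centred, and sub-Gaussian on the scale $W^{-1/2}$. Linear forms in them are controlled by Hoeffding's inequality. For quadratic forms we use the Hanson--Wright inequality \cite{RV}: if $\xi$ has independent admissible coordinates, then
\[ \mathbb P\big\{|\xi^\intercal A\xi-\tr A|>t\big\}\leq C\exp\big(-c\min(t^2/\|A\|_{\rm HS}^2,\,t/\|A\|)\big)~.\]

\subsection{Deleting a group of rows}

Put $\delta_0=c_1/10$ and $\eta_0=10/\delta_0$. Let $m=m(E+\mathrm i\eta)$ with $0\leq\eta\leq\eta_0$, so that $\Im m\geq c$. For $2\leq r\leq4K$ and $1\leq\Lambda\leq W^{1/100}$, we call $G$ \emph{$(r,\Lambda)$-regular} if
\[ \|G_{R_r}\|\leq\Lambda\qquad\text{and}\qquad\max_{i\in R_r}|G_{ii}/m-1|\leq\delta_0~.\]
Claims~\ref{cl:one}--\ref{cl:improve} are to be understood as follows: for each deterministic choice of the parameters, the probability that the hypotheses hold and the conclusion fails is negligible. We only use polynomially many such choices. Define
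\[ \zeta_i=H_{ii}-(HG^{(i)}H)_{ii}+\sum_jS_{i-j}G^{(i)}_{jj}~.\]

\begin{cl}\label{cl:one}
If $G$ is $(r,\Lambda)$-regular, then for $i\in R_{r-1}$ and $j\in R_r\setminus\{i\}$
\[ |G_{ij}|+|G_{ji}|+|\zeta_i|\preceq\Lambda^2W^{-1/2}~,\qquad\frac1{G_{ii}}=-\mathsf d_i-\sum_lS_{i-l}G_{ll}+\zeta_i+O(\Lambda^2/W)~.\]
\end{cl}

\begin{proof}
By \eqref{eq:schur1}, the restriction of $G-G^{(i)}$ to $R_r$ has rank one and norm at most $C\Lambda^2$. With the first identity in \eqref{eq:schur1}, this gives the formula for $1/G_{ii}$. It also gives $\|G^{(i)}_{R_r}\|\leq C\Lambda^2$. The remaining bounds follow by concentration in the $i$-th row, applied to $\zeta_i$, to $G_{ij}=-G_{ii}(HG^{(i)})_{ij}$, and to the analogous formula for $G_{ji}$.
\end{proof}

Let $\mathcal X$ be a deterministic space of dimension at most $k$. Let $Z$ be the set of sites in $R_{4K}$ at which some vector of $\mathcal X$ does not vanish, and assume that $|Z|\leq1$. Products of vectors are taken coordinatewise.

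\begin{cl}\label{cl:group}
Let $G$ be $(r,\Lambda)$-regular, and let $w$ be deterministic and supported in $R_{r-1}\setminus Z$, with $|w_i|\preceq1$. Then, simultaneously for all $x,x'\in\mathcal X$, the vectors $\psi=Gx$ and $\tp=G^\intercal\overline{x'}$ satisfy
\begin{align}
\max_{R_{r-1}\setminus Z}|\psi_i|\preceq W^{-1/2}\|\psi\|_r~,\qquad\sum_iw_i\psi_i&\preceq\Lambda^2W^{1/3}\|\psi\|_r~,\label{eq:b1}\\
\sum_iw_i\big(|\psi_i|^2-|G_{ii}|^2(S|\psi|^2)_i\big)&\preceq\Lambda^2W^{-1/6}\|\psi\|_r^2~,\label{eq:b2}\\
\sum_iw_i\big(\tp_i\psi_i-G_{ii}^2\,(S(\tp\psi))_i\big)&\preceq\Lambda^2W^{-1/6}\|\tp\|_r\|\psi\|_r~.\label{eq:b3}
\end{align}
\end{cl}

\begin{proof}
Split $R_{r-1}$ into intervals of length $b=\lceil W^{1/3}\rceil$, one of which may be shorter. Let $J$ be one of them, with $Z$ removed, and let $U\subset R_r$ be the set of sites within distance $W$ of $J$.

By Claim~\ref{cl:one}, $\|G_J^{-1}\|\leq C$. Hence $(G-G^{(J)})_U$ has rank at most $b$ and norm at most $C\Lambda^2$. Put $g_i=-1/(\mathsf d_i+\sum_jS_{i-j}G^{(J)}_{jj})$ if this number has modulus at most $3$, and $g_i=0$ otherwise. The $g_i$ do not depend on the rows in $J$, and by Claim~\ref{cl:one}
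\begin{equation}\label{eq:gi}
|G_{ij}-g_i\delta_{ij}|\preceq\Lambda^2W^{-1/2}\qquad(i,j\in J)~.
\end{equation}

Let $\phi=G^{(J)}x$, $\widetilde\phi=G^{(J)\intercal}\overline{x'}$, $y=(H\phi)|_J$ and $\ty=(H^\intercal\widetilde\phi)|_J$. Conditionally on $G^{(J)}$, the pairs $(y_i,\ty_i)$, $i\in J$, are independent, centred and sub-Gaussian. The conditional means of $|y_i|^2$ and $\ty_iy_i$ are $(S|\phi|^2)_i$ and $(S(\widetilde\phi\phi))_i$. Thus, with overwhelming probability,
\begin{equation}\label{eq:lln}
\begin{gathered}
|y_i|\preceq W^{-1/2}\|\phi\|_U~,\qquad\sum_{i\in J}w_ig_iy_i\preceq\sqrt{b/W}\,\|\phi\|_U~,\\
\sum_{i\in J}w_i|g_i|^2\big(|y_i|^2-(S|\phi|^2)_i\big)\preceq\frac{\sqrt b}W\,\|\phi\|_U^2~,
\end{gathered}
\end{equation}
and the analogous bounds hold for $\ty_i$ and for $g_i^2\,\ty_iy_i$. They hold for all $x,x'$ at once. Indeed, the vectors $\phi|_U$ and $\widetilde\phi|_U$ range over spaces of dimension at most $k$, determined by $G^{(J)}$, and it suffices to test the corresponding forms on orthonormal bases.

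Now \eqref{eq:schur2} gives $\|\psi-\phi\|_U\leq\Lambda\|y\|\preceq\Lambda W^{-1/3}\|\phi\|_U$. In particular, $\|\phi\|_U\leq2\|\psi\|_U$. Together with \eqref{eq:gi}, it also gives
\[ \psi_i=-g_iy_i+O_*\big(\Lambda^2W^{-2/3}\|\psi\|_U\big)\qquad(i\in J)~.\]
The same holds for $\tp$. The pointwise bound in \eqref{eq:b1} follows. Substituting into \eqref{eq:lln}, we find that $J$ contributes $O_*(\Lambda^2bW^{-2/3}\|\psi\|_U)$ to the sum in \eqref{eq:b1}. It contributes $O_*(\Lambda^2bW^{-7/6}\|\psi\|_U^2)$ to the sum in \eqref{eq:b2}, and similarly for \eqref{eq:b3}. Finally, the number of intervals is $O_*(W/b)$.
\end{proof}

\subsection{The local law: proof of Proposition~\ref{prop:local}}

For $\Im z>0$ or $z=E$, consider
\[ G(z)=\big(H_{[1,n]}-E-(z-E)\one_{R_{4K}}-m(z)D\big)^{-1}~.\]
These inverses exist for the same reason as \eqref{eq:G}, and $G(E)=G_n$. In the next two claims $z=E+\mathrm i\eta$ with $0\leq\eta\leq\eta_0$, $G=G(z)$ and $m=m(z)$. The Ward identity becomes
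\begin{equation}\label{eq:ward2}
\Im\langle x,Gx\rangle=\eta\|\psi\|_{4K}^2+(\Im m)\sum_jD_j|\psi_j|^2~,\qquad\psi=Gx~.
\end{equation}
For small $\eta$ it controls $\psi$ only at the last $W$ sites. The following Harnack-type inequality carries this control into the sample.

\begin{cl}\label{cl:harnack}
Let $G$ be $(r,\Lambda)$-regular, with $|G_{ii}-m|\leq W^{-1/3}$ on $R_r$. Then for all $x\in\mathcal X$ and $\psi=Gx$
\[ \|\psi\|^2_{r-2/\lambda}\preceq\Im\langle x,Gx\rangle+\Lambda^2W^{-1/6}\|\psi\|_r^2~.\]
\end{cl}

\begin{proof}
Let $f=|\psi|^2$ and $\mathcal E=\Lambda^2W^{-1/6}\|\psi\|_r^2$. Take an integer $a\in[n-(r-1)W,n]$, and put $w_i=(i-a)_+/W$ for $i\in\mathbb Z$. By \eqref{eq:b2},
\[ |m|^2\sum_{i\leq n}w_i(Sf)_i\leq\sum_{i\leq n}w_if_i+O_*(\mathcal E)~.\]
The site in $Z$, if there is one, may be included in these sums, since $f_i\geq0$ and $w_i(Sf)_i\preceq W^{-1}\|\psi\|_r^2$. By the symmetry of the step law,
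\[ \sum_{i\leq n}S_{i-j}w_i=w_j+\omega_j-\sum_{i>n}S_{i-j}w_i~,\qquad\omega_j=\frac1W\sum_lS_l\,(l-|j-a|)_+\geq0~.\]
The sum over $i>n$ is at most $CKD_j$, and $1-|m|^2=|m|^2\eta/\Im m\leq C\eta$. So \eqref{eq:ward2} yields
\[ \sum_j\omega_jf_j\preceq\Im\langle x,Gx\rangle+\mathcal E~.\]
We have $\omega_j\geq c\lambda^{-2}$ for $|j-a|\leq(1-1/\lambda)W$, and $O(K)$ such intervals cover $R_{r-2/\lambda}$.
\end{proof}

\begin{cl}\label{cl:improve}
If $G$ is $(r,\Lambda)$-regular and $r\geq K$, then
\[ \max_{i\in R_{r-2\lambda}}|G_{ii}-m|\preceq\Lambda^2W^{-1/2}~,\qquad\|G_{R_{r-3\lambda}}\|\leq\lambda^{C_1}~,\]
where $C_1$ does not depend on $\Lambda$, $r$ or $\eta$.
\end{cl}

\begin{proof}
Put $u_i=G_{ii}/m-1$. Since $D_i+\sum_{j\leq n}S_{i-j}=1$ and $z+m=-1/m$, Claim~\ref{cl:one} gives
\begin{equation}\label{eq:dyson}
(1+u_i)^{-1}=1-m^2(Su)_i+m\zeta_i+O(\Lambda^2/W)~,\qquad i\in R_{r-1}~.
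\end{equation}
Hence $|u_i-m^2(Su)_i|\leq4\delta_0|(Su)_i|+O_*(\Lambda^2W^{-1/2})$, and Claim~\ref{cl:stab} proves the first assertion.

Let $R'=R_{r-2\lambda-1}$ and $R''=R_{r-2\lambda-2}$. Apply Claim~\ref{cl:harnack} on $R_{r-2\lambda}$ to each coordinate vector of $R'$. As $\Lambda^4\leq W^{1/6}$, we get $\|G_{R'}\|^2_{\rm HS}\preceq W$. We now upgrade this to a bound on the operator norm.

Let $A=\Im G_{R'}\geq0$ and $B=A(\one+A)^{-1}$. For $i\in R''$, let $\Pi_i$ be the coordinate projection onto $[i-W,i)$. Then $\tr\Pi_iA\geq cW$, and by the Cauchy--Schwarz inequality
\[ \tr\Pi_iB\geq\frac{(\tr\Pi_iA)^2}{\tr\Pi_i(A+A^2)}\geq\lambda^{-C_2}W~.\]
Fix $J\subset R''$ with $|J|\leq\lambda^{-C_3}W$, where $C_3=2C_2+5$. Define $A^J$ and $B^J$ in the same way from $G^{(J)}$; they too are non-negative. By \eqref{eq:schur1}, the matrix $B-B^J=(\one+A^J)^{-1}-(\one+A)^{-1}$ has rank at most $2|J|$. Its norm is at most $1$. Therefore
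\[ \sum_jS_{i-j}B^J_{jj}\geq c\lambda^{-C_2}\qquad(i\in J)~.\]

Let $M=(H_{ji})_{j\in R',\,i\in J}$. The matrix $B^J$ is independent of $M$, vanishes on $J$, and satisfies $\|B^J\|\leq1$ and $\|B^J\|_{\rm HS}^2\leq4KW$. For a fixed unit vector $v\in\mathbb C^J$, the conditional mean of $\langle Mv,B^JMv\rangle$ is $\sum_i|v_i|^2\sum_jS_{i-j}B^J_{jj}$. By the Hanson--Wright inequality, the deviation from this mean exceeds $\lambda^{-C_2-1/2}$ with probability at most $C\exp(-c\lambda^{-2C_2-4}W)$. A $\frac14$-net of the unit sphere has at most $e^{C|J|}$ points. Thus, outside an event of negligible probability, \eqref{eq:schur1} gives
\[ -\Im G_J^{-1}\geq M^*A^JM\geq M^*B^JM\geq c\lambda^{-C_2}~,\]
so that $\|G_J\|\leq C\lambda^{C_2}$. Finally, split $R''$ into $O_*(1)$ intervals of length at most $\frac12\lambda^{-C_3}W$, and let $J$ run over the unions of two of them. This bounds every block of $G_{R''}$, and hence its norm.
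\end{proof}

\paragraph{Proof of \eqref{eq:local}.}
We decrease $\eta$ step by step, shrinking the region slightly each time.

At $\eta=\eta_0$, the Ward identity bounds the norms of $G$ and $G^{(i)}$ on $R_{4K}$ by $1/\eta_0$. With overwhelming probability, $\sum_j|H_{ij}|^2\leq2$ for all $i\in R_{4K}$. Then \eqref{eq:schur1} gives $|m/G_{ii}-1|\leq3/\eta_0$ on $R_{4K-1}$, so $G$ is $(4K-1,1)$-regular.

For every $x$, the function $F(z)=\langle x,G(z)x\rangle$ is holomorphic in the upper half-plane, with $\Im F\geq0$. The same is true of $F=m$. By the Schwarz--Pick lemma,
\[ |F(E+\mathrm i(1-\epsilon)\eta)-F(E+\mathrm i\eta)|\leq C\epsilon\,|F(E+\mathrm i\eta)|\qquad(0<\epsilon\leq\tfrac12)~.\]
The norm of a matrix is at most twice its numerical radius. Hence, for a sufficiently small constant $\epsilon$, the conclusion of Claim~\ref{cl:improve} at $\eta$ implies that $G$ is $(r-3\lambda,4\lambda^{C_1})$-regular at $(1-\epsilon)\eta$. After $O(\lambda)$ steps we reach $\eta\leq e^{-5\lambda}$, while $r$ has decreased by only $O(\lambda^2)=o(K)$.

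A crude bound suffices to pass to $\eta=0$. At $z=E$, the number $1/G_{ii}-H_{ii}$ is independent of $H_{ii}$, whose density is at most $C\sqrt W$. So, with overwhelming probability, all $|G_{ii}|$ with $i\in R_{4K}$ are at most $e^\lambda$, and so are all $|G_{jj}^{(i)}|$ with $i,j\in R_{4K}$. By \eqref{eq:schur1} and $\Im G\geq0$,
\[ G_{ij}G_{ji}=G_{ii}(G_{jj}-G^{(i)}_{jj})~,\qquad|G_{ij}-\overline{G_{ji}}|\leq2\sqrt{|G_{ii}G_{jj}|}~.\]
Consequently $|G_{ij}|\leq4e^\lambda$ and $\|G(E)_{R_{4K}}\|\leq e^{2\lambda}$. By the resolvent identity, $G(E)$ and $G(E+\mathrm i\eta)$ differ on $R_{4K}$ by $O(e^{-\lambda})$ when $\eta\leq e^{-5\lambda}$. Thus $G(E)$ is $(\frac72K,4\lambda^{C_1})$-regular. Claims~\ref{cl:one} and~\ref{cl:improve} at $\eta=0$ now give \eqref{eq:local}. They also give \eqref{eq:dyson} and $\zeta_i\preceq W^{-1/2}$ on $R_{3K}$. Let $\Omega$ be the event on which all this holds.

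\paragraph{Proof of \eqref{eq:aver}.}
For $J\subset R_{2K}$ with $|J|\leq2$, let $\chi_J$ be the indicator of $\|G^{(J)}_{R_{3K}}\|\leq\lambda^{C_4}$. By \eqref{eq:schur1}, we can choose $C_4$ so that $\chi_J=1$ on $\Omega$. Define $\zeta_i^{(j)}$ like $\zeta_i$, with $G^{(ij)}$ in place of $G^{(i)}$, and put $\varepsilon_{ij}=\chi_i\zeta_i-\chi_{ij}\zeta_i^{(j)}$.

Both terms of $\varepsilon_{ij}$ have mean zero with respect to the $i$-th row, and the second does not depend on the $j$-th row. Hence
\[ \E\,\chi_i\zeta_i\,\overline{\chi_j\zeta_j}=\E\,\varepsilon_{ij}\overline{\varepsilon_{ji}}\qquad(i\neq j)~.\]
When $\chi_i=\chi_{ij}=1$, the variable $\varepsilon_{ij}$ is a centred quadratic form in the $i$-th row, whose matrix $G^{(ij)}-G^{(i)}$ has rank one and norm $\preceq1$ on $R_{3K}$. The complementary event contributes negligibly. So $\E|\varepsilon_{ij}|^2\preceq W^{-2}$, while $\E|\chi_i\zeta_i|^2\preceq W^{-1}$. It follows that
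\begin{equation}\label{eq:fa}
\Big\|\one_\Omega\sum_{i\leq n}S_{a-i}\zeta_i\Big\|_{L^2(\mathbb P)}\preceq W^{-1}\qquad\text{for }a\in R_K\cup\{n+1\}~.
\end{equation}
On $\Omega$, equation \eqref{eq:dyson} gives
\begin{equation}\label{eq:lin}
u_i=m^2(Su)_i-m\zeta_i+O_*(W^{-1})~,\qquad i\in R_{2K}~.
\end{equation}
Apply $S$ to \eqref{eq:lin}, and use Claim~\ref{cl:stab} for $v=\one_\Omega Su$, with values in $L^2(\mathbb P)$. By \eqref{eq:fa}, $\|v_i\|_{L^2(\mathbb P)}\preceq W^{-1}$ on $R_1$. Now sum \eqref{eq:lin} against $s_i$, and use \eqref{eq:fa} with $a=n+1$.\qed

\subsection{Waves from a remote source: proof of Proposition~\ref{prop:wave}}

Here $G=G_n$ and $Z=\varnothing$. By Proposition~\ref{prop:local}, we may use Claims~\ref{cl:group} and~\ref{cl:harnack} with $r\leq3K$ and $\Lambda\preceq1$. Whatever is proved for $\psi$ holds for $\tp$, because $H^\intercal$ also satisfies (A)--(B) and $\langle\overline{x'},G^\intercal\overline{x'}\rangle=\langle x',Gx'\rangle$. By \eqref{eq:ward}, our normalisation means that
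\begin{equation}\label{eq:norm}
\sum_jD_j|\psi_j|^2=1/\Im m~.
\end{equation}

\begin{cl}\label{cl:mass}
With overwhelming probability, $\|\psi\|_K\preceq1$ for all normalised $x\in\mathcal X$.
\end{cl}

\begin{proof}
We first prove the crude bound
\begin{equation}\label{eq:crude}
\|\psi\|_{2K}\leq e^{C\lambda K}~.
\end{equation}
Let $J\subset R_{2K}$ consist of $k$ consecutive sites, and let $j\notin J$ be within distance $W/2$ of $J$. Condition on $G^{(J)}$. Regard $\phi_j=(G^{(J)}x)_j$ and $y_i=\sum_lH_{il}\phi_l$, $i\in J$, as linear functionals on $\mathcal X$. In a fixed basis, the $y_i$ are the rows of a $k\times k$ matrix. Let $\mathsf M$ be a minor of the largest order which does not vanish identically as a polynomial in the $H_{il}$, and let $J'$ index its rows. Almost surely $\mathsf M\neq0$.

The functional $\phi_j$ lies in the span of $(y_i)_{i\in J'}$. This is clear if $J'=J$. Otherwise, for $i\in J\setminus J'$, the functional $y_i+t\phi_j$ lies in this span for every $t$, by the maximality of $\mathsf M$. By Cramer's rule,
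\[ \phi_j=\sum_{i\in J'}\frac{\partial\mathsf M/\partial H_{ij}}{\mathsf M}\;y_i~.\]
As $\mathsf M$ is affine in $H_{ij}$, each coefficient either vanishes or equals $(H_{ij}-\alpha)^{-1}$, with $\alpha$ independent of $H_{ij}$. With overwhelming probability, all these coefficients are at most $e^\lambda$ in modulus.

By \eqref{eq:schur2} and \eqref{eq:local}, $\|y\|\leq C\|\psi\|_J$, and hence $|\psi_j|\leq Ce^\lambda\|\psi\|_J$. For the last $k$ sites, $\|\psi\|_J\leq C$ by \eqref{eq:norm}. Moving $J$ to the left $O(K)$ times, we obtain \eqref{eq:crude}.

Claim~\ref{cl:harnack} gives $\|\psi\|^2_{r-2/\lambda}\leq\lambda^C+W^{-1/7}\|\psi\|_r^2$ for $K\leq r\leq2K$. Iterate this from $r=2K$ down to $r=K$, which takes about $\lambda K/2$ steps. Then
\[ \|\psi\|_K^2\leq2\lambda^C+W^{-\lambda K/15}e^{C\lambda K}\preceq1~.\qedhere\]
\end{proof}

\paragraph{Proof of \eqref{eq:w1}.}
The first two bounds follow from \eqref{eq:b1} and Claim~\ref{cl:mass}. For the third, the numbers of Claim~\ref{cl:walk} satisfy
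\[ (\pi_j-\pi_\infty)-\sum_{i\leq n}S_{i-j}(\pi_i-\pi_\infty)=s_j-\pi_\infty D_j~,\qquad j\leq n~.\]
Apply \eqref{eq:b2} with $r=K$ and the bounded weight $W(\pi_i-\pi_\infty)\one_{R_{K-1}}(i)$. We have $|G_{ii}|^2=1+O_*(W^{-1/2})$, and the truncation of the weight costs $O_*(e^{-cK})$. Hence
\[ W\sum_j(s_j-\pi_\infty D_j)|\psi_j|^2\preceq W^{-1/6}~.\]
By \eqref{eq:norm} and Claim~\ref{cl:walk}, this is the required estimate.

\paragraph{Proof of \eqref{eq:w2}.}
For $t\in\{0,W^{-1/12}\}$, let
\[ G^t=(G^{-1}-tw)^{-1}~,\qquad\psi^t=G^tx~,\qquad\tp^t=(G^t)^\intercal\overline{x'}~.\]
By the Neumann series, $\|(G^t-G)_{R_K}\|\preceq t$. So $G^t$ is $(K,\Lambda)$-regular with $\Lambda\preceq1$. The same series shows that $\|\psi^t\|_K$ and $\|\tp^t\|_K$ are $\preceq1$, and that
\begin{equation}\label{eq:taylor}
(\tp^t)^\intercal w\,\psi^t=\tp^\intercal w\,\psi+2t\,\tp^\intercal w\,G\,w\,\psi+O_*(t^2)~.
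\end{equation}
Put $v=S(\tp^t\psi^t)$, so that $|v_j|\preceq W^{-1}$ on $R_{K-1}$. Apply \eqref{eq:b3} to $G^t$ with the weights $(WS_{j-i})_i$. This gives
\[ v_j=\sum_{i\leq n}S_{j-i}\,(G^t_{ii})^2\,v_i+O_*(W^{-7/6})~,\qquad j\in R_{K-2}~.\]
Since $|(G^t_{ii})^2-m^2|\leq c_1$, Claim~\ref{cl:stab} yields $|v_j|\preceq W^{-7/6}$ on $R_1$. Using \eqref{eq:b3} once more, now with the weight $w$, we get $(\tp^t)^\intercal w\,\psi^t\preceq W^{-1/6}$.

For $t=0$, this is the first bound in \eqref{eq:w2}. For $t=W^{-1/12}$, it gives the second one by \eqref{eq:taylor}.\qed

\section{On generalisations}

We close with some questions which are not settled here.

\paragraph{Singular distributions.}
The localisation theorem of \cite{MS} requires no regularity of the entries, and we expect the same of Theorem~\ref{thm:1}. The bounded density plays no part in the computation of $\ell$. It was used for the invertibility of various matrices, in Claims~\ref{cl:flux} and~\ref{cl:lyap}, in the passage from $\eta=e^{-5\lambda}$ to $\eta=0$, and in \eqref{eq:crude}. For Bernoulli entries these steps would need other arguments.

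\paragraph{Other profiles and energies.}
Apart from the definition of the exponents, translation invariance enters through the explicit test functions of Claims~\ref{cl:walk} and~\ref{cl:harnack}. We expect the method to extend to periodic variance profiles, such as that of the Wegner orbital model, with $\sigma^2$ replaced by the effective variance of the corresponding random walk. At the spectral edges $E=\pm2$, Claim~\ref{cl:stab} degenerates and a different scaling is expected. The exponent $1/13$ in \eqref{eq:thm1} has not been optimised.

\paragraph{Eigenvalue statistics.}
Theorem~\ref{thm:2} describes the critical regime $n\asymp W^2$ at a single energy. The local eigenvalue statistics in this regime would require the joint evolution of $G_n$ at energies differing by $O(W^{-2})$.

\end{document}
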